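\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Mbar}{\overline{\cM}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Hodge Integrals and Point Counts over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rational functions which evaluate two-partition Hodge integrals
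are Fourier coefficients on finite general linear groups.
This gives a closed formula for the number of representations of a multiplicative
preprojective algebra, for every quiver, dimension vector and parameter.
It follows that the Gopakumar-Vafa invariants of local toric Fano surfaces,
in all genera and degrees, are up to sign the coefficients of the point counts of explicit affine varieties.
It also follows that a generic multiplicative quiver variety is nonempty exactly when its
dimension vector is a root, and is then irreducible.
We end with examples.
\end{abstract}
\maketitle

\section{Introduction}

Given two partitions $\mu^+$ and $\mu^-$, consider the Hodge integrals
\begin{equation} \label{eqn:Hodge}
\int_{\Mbar_{g, l(\mu^+)+l(\mu^-)}}
\frac{\Lambda_g^{\vee}(1)\Lambda_g^{\vee}(\tau)\Lambda_g^{\vee}(-1-\tau)}
{\prod_i (1-\mu_i^+\psi_i)\prod_j(\tau-\mu_j^-\psi_{l(\mu^+)+j})},
\qquad \Lambda_g^{\vee}(x)=\sum_{i}(-1)^i\lambda_ix^{g-i}.
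\end{equation}
Zhou \cite{Zho1} collected them, with explicit prefactors, into all genus series
$G_{\mu^+,\mu^-}(\lambda;\tau)$. He conjectured, and Liu, Liu and Zhou \cite{LLZ} proved, that
\begin{equation} \label{eqn:Zhou}
\exp\Big(\sum G_{\mu^+,\mu^-}\,p^+_{\mu^+}p^-_{\mu^-}\Big)
=\sum_{\mu,\nu} q^{(\kappa_{\mu}\tau+\kappa_{\nu}/\tau)/2}\,\cW_{\mu,\nu}(q)\,s^+_{\mu}s^-_{\nu},
\qquad q=e^{\sqrt{-1}\lambda},
\end{equation}
where $\cW_{\mu,\nu}$ is a large $N$ limit of the $U(N)$ invariant of the Hopf link.
By localization this determines the Gromov-Witten invariants of local toric surfaces \cite{Iqb, Zho2},
and hence their Gopakumar-Vafa invariants $n_{g,\beta}$ \cite{GV}.

One would like to know what the numbers $n_{g,\beta}$ count.
Their integrality was proved combinatorially by Peng \cite{Pen} and Konishi \cite{Kon}.
For local $\bP^2$ and $\bP^1\times\bP^1$, Zhao \cite{Zha} has recently identified them with the
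invariants that Maulik and Toda define by perverse sheaves.
In this paper we give an answer of a different kind.
We take $q$ to be the order of a finite field,
and we find that the resulting numbers count solutions of matrix equations.

Let $\Gamma$ be a finite quiver with vertex set $I$, loops and multiple arrows being allowed,
and fix $\gamma\in\bN^I$.
For a field $K$, $\alpha\in\bN^I$ and $\xi\in(K^{\times})^I$, let $X_{\alpha}(\xi)$ be the
affine variety of the following data.
To each arrow $e: t(e)\to h(e)$ one attaches linear maps
$$a_e:K^{\alpha_{t(e)}}\to K^{\alpha_{h(e)}},\qquad b_e:K^{\alpha_{h(e)}}\to K^{\alpha_{t(e)}},
\qquad \det(1+a_eb_e)\neq 0,$$
and to each vertex $i$ one attaches unipotent matrices $u_{i,1},\dots,u_{i,\gamma_i}\in GL_{\alpha_i}$.
They are required to satisfy
\begin{equation} \label{eqn:Relation}
\prod_{h(e)=i}(1+a_eb_e)\prod_{t(e)=i}(1+b_ea_e)^{-1}\prod_{j=1}^{\gamma_i}u_{i,j}=\xi_i,
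\qquad i\in I,
\end{equation}
with the factors taken in any fixed order.
The group $GL_{\alpha}=\prod_i GL_{\alpha_i}$ acts, and we put $M_{\alpha}(\xi)=X_{\alpha}(\xi)/\!/GL_{\alpha}$.
For $\gamma=0$, (\ref{eqn:Relation}) defines the multiplicative preprojective algebra of
Crawley-Boevey and Shaw \cite{CBS}, and $M_{\alpha}(\xi)$ is a multiplicative quiver variety.
Write $\xi^{\alpha}=\prod_i\xi_i^{\alpha_i}$ and
$$p(\alpha)=1-\sum_i\alpha_i^2+\sum_e\alpha_{t(e)}\alpha_{h(e)}+\sum_i\gamma_i\binom{\alpha_i}{2}.$$
We call $\xi$ {\em generic} for $\alpha\neq0$ if $\xi^{\alpha}=1$ and $\xi^{\alpha'}\neq1$ for all $0<\alpha'<\alpha$,
in the componentwise order.

On the combinatorial side, put a partition $\mu^i$ at each vertex and define
\begin{equation} \label{eqn:Z}
Z(q;y)=\sum_{(\mu^i)}\prod_{i\in I}\cW_{\mu^i}^2\,q^{(\gamma_i-2)\kappa_{\mu^i}/2}
\big((-1)^{\gamma_i}y_i\big)^{|\mu^i|}
\prod_e\frac{\cW_{\mu^{t(e)},\mu^{h(e)}}}{\cW_{\mu^{t(e)}}\cW_{\mu^{h(e)}}}.
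\end{equation}
Define rational functions $\Omega_{\alpha}(q)$ by
\begin{equation} \label{eqn:Omega}
Z(q;y)=\Exp\Big(\sum_{\alpha\neq0}(-1)^{\gamma\cdot\alpha}
\frac{\Omega_{\alpha}(q)}{(q^{1/2}-q^{-1/2})^2}\,y^{\alpha}\Big).
\end{equation}
The notation is explained in Section \ref{sec:Pre}. Our main result is the following:

\begin{Theorem} \label{thm:Main}
For every finite field $\bF_q$ and every $\xi\in(\bF_q^{\times})^I$,
\begin{equation} \label{eqn:Main}
\sum_{\alpha}(-1)^{\gamma\cdot\alpha}q^{1-p(\alpha)}
\frac{|X_{\alpha}(\xi)(\bF_q)|}{|GL_{\alpha}(\bF_q)|}\,y^{\alpha}
=\Exp\Big(\frac{q}{q-1}\sum_{\alpha\neq0,\ \xi^{\alpha}=1}(-1)^{\gamma\cdot\alpha}\Omega_{\alpha}(q)\,y^{\alpha}\Big).
\end{equation}
If $\xi$ is generic for $\alpha$, the number of isomorphism classes of solutions of (\ref{eqn:Relation})
over $\bF_q$ is $q^{p(\alpha)}\Omega_{\alpha}(q)$.
This is also the $E$-polynomial of $M_{\alpha}(\xi)$ for every generic $\xi\in(\bC^{\times})^I$.
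\end{Theorem}

Now let $S$ be a smooth projective toric surface with $-K_S$ nef,
and let $C_1,\dots,C_l$ be its cycle of invariant curves.
Take $\Gamma$ to be the oriented $l$-cycle and $\gamma_i=-K_S\cdot C_i$.
For $\beta\in H_2(S;\bZ)$ let $M_{\beta}$ be the disjoint union of the varieties $M_{\alpha}(\xi)$ over all
$\alpha$ with $\sum_i\alpha_i[C_i]=\beta$, each taken with a generic $\xi$.

\begin{Theorem} \label{thm:GV}
Suppose $-K_S\cdot\beta>0$, and let $g_{\beta}=1+\frac12\beta\cdot(\beta+K_S)$.
The Gopakumar-Vafa invariants of the total space of $K_S$ satisfy
\begin{equation} \label{eqn:GVCount}
|M_{\beta}(\bF_q)|=\sum_{g\geq0}(-1)^{K_S\cdot\beta+g-1}\,n_{g,\beta}\;q^{g_{\beta}-g}(q-1)^{2g}.
\end{equation}
\end{Theorem}

The left-hand side means the number of isomorphism classes of solutions,
over any $\bF_q$ that contains generic parameters.
By deformation the theorem also covers all del Pezzo surfaces of degree at least $3$.

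The functions $\cW_{\mu,\nu}$ originate in affine Kac-Moody algebras.
Our last result ties them to arbitrary symmetric ones.
When $\Gamma$ has no loops, the roots below are those of the Kac-Moody algebra with Dynkin diagram $\Gamma$.

\begin{Theorem} \label{thm:Roots}
Let $\gamma=0$.
\begin{itemize}
\item[(a)] $\Omega_{\alpha}\neq0$ if and only if $\alpha$ is a positive root of $\Gamma$.
In that case $\Omega_{\alpha}=q^{p(\alpha)}+\text{lower terms}$.
\item[(b)] Let $\xi\in(\bC^{\times})^I$ be arbitrary.
Consider the unordered decompositions $\alpha=\beta_1+\dots+\beta_r$, $r\geq1$,
into positive roots with $\xi^{\beta_j}=1$.
Then $X_{\alpha}(\xi)$ is nonempty if and only if such a decomposition exists. In that case
$$\dim X_{\alpha}(\xi)=\alpha\cdot\alpha-1+p(\alpha)+\max\sum_jp(\beta_j),$$
and the number of irreducible components of this dimension is the number of decompositions attaining the maximum.
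\item[(c)] If the maximum is attained only for $r=1$, then $X_{\alpha}(\xi)$ is irreducible.
In particular, for generic $\xi$ the variety $M_{\alpha}(\xi)$ is nonempty if and only if $\alpha$ is a root,
and it is then irreducible of dimension $2p(\alpha)$.
\end{itemize}
\end{Theorem}

Counting points by the character theory of $GL_n(\bF_q)$ is the method of Hausel and
Rodriguez-Villegas \cite{HRV}.
With Letellier \cite{HLRV1, HLRV2} they found the $E$-polynomials of generic character varieties of punctured
surfaces and proved their connectedness.
In genus zero these are multiplicative quiver varieties of star-shaped quivers.
Scognamiglio \cite{Sco} removed the genericity assumption in that setting,
and Hausel, Mereb and Wong \cite{HMW} treated a class of wild character varieties.
The case $\alpha=(1,\dots,1)$ for arbitrary graphs was studied by Dancso, McBreen and Shende \cite{DMS}.
The relation between character varieties and curve counting on local curves is due to
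Chuang, Diaconescu and Pan \cite{CDP}.
To our knowledge there was no formula for general quivers and dimension vectors,
and none of this kind for a compact surface in a Calabi-Yau threefold.
Nonemptiness and irreducibility for general quivers were left open in \cite{CBS, ST}.
The additive counterparts of our statements are due to Kac \cite{Kac}, Hua \cite{Hua},
Crawley-Boevey \cite{CB} and Mozgovoy \cite{Moz}.

The new ingredient is Theorem \ref{thm:Edge}, which identifies the contribution of one arrow to the count
with Zhou's skew Schur function formula for $\cW_{\mu,\nu}$.

Section \ref{sec:Pre} fixes notation and lists the results we quote.
In Section \ref{sec:Fourier} we realize $\cW_{\mu,\nu}$ and the framing factor over finite fields.
Theorems \ref{thm:Main}, \ref{thm:GV} and \ref{thm:Roots} are proved in
Sections \ref{sec:Formula}, \ref{sec:Toric} and \ref{sec:Leading} respectively.
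Section \ref{sec:Examples} contains examples.

\section{Preliminaries}
\label{sec:Pre}

\subsection{Partitions}
Our conventions are those of \cite{Mac}.
The set of all partitions, the empty one included, is $\cP$.
For $\mu\in\cP$ we write $\mu'$ for the transpose and $h(x)$ for the hook length of a square $x$, and we put
$$n(\mu)=\sum_j(j-1)\mu_j,\qquad \kappa_{\mu}=2n(\mu')-2n(\mu).$$
One has $\sum_xh(x)=n(\mu)+n(\mu')+|\mu|$ and $2n(\mu')+|\mu|=\sum_j\mu_j^2$.
We abbreviate $[k]=q^{k/2}-q^{-k/2}$.

\subsection{Symmetric functions}
We need two identities for skew Schur functions (\cite[I.5]{Mac}, \cite[\S4]{Zho1}):
\begin{align}
& \sum_{\mu}s_{\mu}(x)s_{\mu/\rho}(x')=s_{\rho}(x)\exp\sum_{k\geq1}\frac{p_k(x)p_k(x')}{k}, \label{eqn:Cauchy}\\
& \sum_{\rho}(-1)^{|\mu|-|\rho|}s_{\rho}\,s_{\mu'/\rho'}=0\qquad(\mu\neq\emptyset). \label{eqn:Orth}
\end{align}
For $f\in\bQ(q)[[y_i: i\in I]]$ without constant term, put
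$$\Exp f=\exp\sum_{k\geq1}\frac1kf(q^k;y^k),$$
and let $\Log$ be the inverse operation.
When $q$ is a number, as in (\ref{eqn:Main}), one first applies $\Exp$ and then evaluates.

\subsection{The functions $\cW_{\mu,\nu}$}
These are the rational functions of $q^{1/2}$ given for $|q|>1$ by
$$\cW_{\mu}=s_{\mu}(q^{-1/2},q^{-3/2},\dots),\qquad
\cW_{\mu,\nu}=\cW_{\mu}\,s_{\nu}(q^{\mu_1-1/2},q^{\mu_2-3/2},\dots).$$
Let $D_{\mu/\rho}(q)$ be the image of $s_{\mu/\rho}$ under $p_k\mapsto(-1)^{k-1}/[k]$.
For $|q|<1$ it equals $s_{\mu/\rho}(-q^{1/2},-q^{3/2},\dots)$.
By \cite[Proposition 5.1 and Theorem 5.1]{Zho1},
\begin{align}
& D_{\mu}=q^{-\kappa_{\mu}/2}\cW_{\mu}=\frac{q^{-\kappa_{\mu}/4}}{\prod_{x\in\mu}[h(x)]}
=\frac{q^{n(\mu)+|\mu|/2}}{\prod_{x\in\mu}(q^{h(x)}-1)}, \label{eqn:D}\\
& \cW_{\mu,\nu}=q^{(\kappa_{\mu}+\kappa_{\nu})/2}\sum_{\rho}D_{\mu/\rho}D_{\nu/\rho}. \label{eqn:Key}
\end{align}
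Hence the ratio $\cH_{\mu,\nu}=\cW_{\mu,\nu}/(\cW_{\mu}\cW_{\nu})$ lies in $\bQ(q)$ and has two expressions:
\begin{equation} \label{eqn:H}
\cH_{\mu,\nu}=\frac{\sum_{\rho}D_{\mu/\rho}D_{\nu/\rho}}{D_{\mu}D_{\nu}}
=\frac{s_{\nu}(q^{\mu_1-1},q^{\mu_2-2},\dots)}{s_{\nu}(q^{-1},q^{-2},\dots)}.
\end{equation}
For $\vec\mu=(\mu^i)\in\cP^I$ put $|\vec\mu|=(|\mu^i|)\in\bN^I$.
Then (\ref{eqn:Z}) reads $Z=\sum_{\vec\mu}T_{\vec\mu}(q)y^{|\vec\mu|}$, where
\begin{equation} \label{eqn:T}
T_{\vec\mu}=\prod_iD_{\mu^i}^2\big((-1)^{|\mu^i|}q^{\kappa_{\mu^i}/2}\big)^{\gamma_i}
\prod_e\cH_{\mu^{t(e)},\mu^{h(e)}}\in\bQ(q).
\end{equation}
The poles of $T_{\vec\mu}$ in $\bC^{\times}$ are roots of unity.
The definition of $D_{\mu/\rho}$ gives $D_{\mu/\rho}(q^{-1})=(-1)^{|\mu|-|\rho|}D_{\mu'/\rho'}(q)$.
So inverting $q$ in $T_{\vec\mu}$ amounts to transposing all the partitions, and therefore
\begin{equation} \label{eqn:Palin}
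\Omega_{\alpha}(q^{-1})=\Omega_{\alpha}(q).
\end{equation}

\subsection{Characters of finite general linear groups}
Put $G_n=GL_n(\bF_q)$. The following facts are due to Green; see \cite[Chapter IV]{Mac} and \cite{Zel}.

Let $\Theta$ be the union over $d\geq1$ of the sets of Frobenius orbits of size $d$ in the character group of
$\bF_{q^d}^{\times}$.
For $\theta\in\Theta$ let $d_{\theta}$ be its size, let $q_{\theta}=q^{d_{\theta}}$,
and let $\omega_{\theta}$ be the restriction to $\bF_q^{\times}$ of any of its members.
The irreducible representations $\pi_{\mu}$ of $G_n$ are indexed by the maps $\mu:\Theta\to\cP$ with
$\sum_{\theta}d_{\theta}|\mu(\theta)|=n$.
A scalar $c\in\bF_q^{\times}$ acts on $\pi_{\mu}$ by $\prod_{\theta}\omega_{\theta}(c)^{|\mu(\theta)|}$.

Let $\pi$ be a representation of $G_n$,
and let $U$ be the unipotent radical of a parabolic subgroup with Levi factor $G_r\times G_{n-r}$.
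Write the space of invariants as
$$\pi^U=\bigoplus_{\sigma}\sigma\boxtimes(\pi/\sigma),$$
with $\sigma$ running over the irreducible representations of $G_r$.
The representation $\pi/\sigma$ of $G_{n-r}$ is the same for the upper and the lower parabolic subgroup.
Under the linear extension of $\pi_{\mu}\mapsto\bigotimes_{\theta}s_{\mu(\theta)}$,
the representation $\pi_{\mu}/\pi_{\rho}$ corresponds to $\bigotimes_{\theta}s_{\mu(\theta)/\rho(\theta)}$.

We label so that the trivial representation has a partition with one row.
Put $D(\pi)=q^{n^2/2}\dim\pi/|G_n|$.
By (\ref{eqn:D}), Green's degree formula says $D(\pi_{\mu})=\prod_{\theta}D_{\mu(\theta)}(q_{\theta})$.
By linearity,
\begin{equation} \label{eqn:Degree}
D(\pi_{\mu}/\pi_{\rho})=\prod_{\theta}D_{\mu(\theta)/\rho(\theta)}(q_{\theta}).
\end{equation}

\subsection{Point counts and $E$-polynomials} \label{sec:Katz}
For a complex variety $X$ put $E(X;u,v)=\sum(-1)^kh_c^{a,b;k}(X)u^av^b$,
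where $h_c^{a,b;k}$ are the mixed Hodge numbers of $H_c^k(X)$.
Suppose $X$ has a model over a finitely generated subring $R\subset\bC$,
and there is a polynomial $P$ such that every homomorphism $R\to\bF_q$ gives a scheme with $P(q)$ rational points.
Then $E(X;u,v)=P(uv)$ by a theorem of Katz \cite[Appendix]{HRV}, and we call $P$ the $E$-polynomial.
It vanishes exactly when $X$ is empty.
Otherwise its degree is $\dim X$, and its leading coefficient is the number of irreducible components of that dimension.
It is enough to assume $P\in\bQ(q)$,
since a rational function with integer values at infinitely many integers is a polynomial.

\section{A Realization of $\cW_{\mu,\nu}$ over Finite Fields}
\label{sec:Fourier}

\subsection{Pairs of matrices}

\begin{theorem} \label{thm:Edge}
Let $\pi_{\mu}$ and $\pi_{\nu}$ be irreducible representations of $G_m$ and $G_n$. Then
\begin{equation} \label{eqn:Edge}
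\sum_{a,b}\pi_{\mu}(1+ba)^{-1}\otimes\pi_{\nu}(1+ab)
=q^{mn}\prod_{\theta\in\Theta}\cH_{\mu(\theta),\nu(\theta)}(q_{\theta})\cdot\mathrm{Id},
\end{equation}
where the sum is over all $a:\bF_q^m\to\bF_q^n$ and $b:\bF_q^n\to\bF_q^m$ with $1+ab$ invertible.
\end{theorem}

\begin{proof}
The set of pairs $(a,b)$ is stable under $G_m\times G_n$.
So the left-hand side commutes with this group, and it is a scalar by Schur's lemma.
We compute its trace.

The contribution of a given $a$ to the trace depends only on its rank $r$.
The number of matrices of rank $r$ is
\begin{equation} \label{eqn:Rank}
\frac{|G_m||G_n|}{|G_r||G_{m-r}||G_{n-r}|\,q^{r(m-r)+r(n-r)}}.
\end{equation}
Choose bases so that
$$a=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad
b=\begin{pmatrix}g-1&b_{12}\\b_{21}&b_{22}\end{pmatrix},\quad
1+ba=\begin{pmatrix}g&0\\b_{21}&1\end{pmatrix},\quad
1+ab=\begin{pmatrix}g&b_{12}\\0&1\end{pmatrix}.$$
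The only condition on $b$ is $g\in G_r$.
The block $b_{22}$ gives a factor $q^{(m-r)(n-r)}$.
As $b_{12}$ varies, $1+ab$ runs over a coset of a unipotent radical $U$.
The sum of the character of $\pi_{\nu}$ over this coset is $|U|$ times the trace of $(g,1)$ on $\pi_{\nu}^U$, that is,
$$q^{r(n-r)}\sum_{\sigma}\operatorname{tr}\sigma(g)\,\dim(\pi_{\nu}/\sigma).$$
In the same way the sum over $b_{21}$ gives
$q^{r(m-r)}\sum_{\sigma}\operatorname{tr}\sigma(g^{-1})\dim(\pi_{\mu}/\sigma)$.
We sum the product over $g$ by the orthogonality of characters, and multiply by (\ref{eqn:Rank}).
The trace is thus
$$|G_m||G_n|\sum_r\sum_{\sigma\in\operatorname{Irr}G_r}q^{(m-r)(n-r)}
\frac{\dim(\pi_{\mu}/\sigma)}{|G_{m-r}|}\cdot\frac{\dim(\pi_{\nu}/\sigma)}{|G_{n-r}|}.$$
Since $2(m-r)(n-r)=(m-r)^2+(n-r)^2-(m-n)^2$, this equals
$$|G_m||G_n|\,q^{-(m-n)^2/2}\sum_{\rho:\Theta\to\cP}D(\pi_{\mu}/\pi_{\rho})D(\pi_{\nu}/\pi_{\rho}).$$
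Divide by $\dim\pi_{\mu}\dim\pi_{\nu}=|G_m||G_n|q^{-(m^2+n^2)/2}D(\pi_{\mu})D(\pi_{\nu})$.
By (\ref{eqn:Degree}) the sum over $\rho$ factors over $\Theta$,
and the first expression in (\ref{eqn:H}) gives (\ref{eqn:Edge}).
\end{proof}

\subsection{Unipotent matrices}
The framing factor $(-1)^{|\mu|}q^{\kappa_{\mu}/2}$ has a similar meaning.
The next lemma is a known consequence of the duality of Alvis, Curtis and Kawanaka
(cf. \cite[Chapter 9]{DM}). We give a short proof.

\begin{lemma} \label{lm:Unip}
For an irreducible representation $\pi_{\mu}$ of $G_n$,
$$\sum_{u\ \mathrm{unipotent}}\pi_{\mu}(u)
=(-1)^nq^{\binom n2}\prod_{\theta}(-1)^{|\mu(\theta)|}q_{\theta}^{\kappa_{\mu(\theta)}/2}\cdot\mathrm{Id}.$$
\end{lemma}

\begin{proof}
For a representation $\pi$ of $G_n$ put $D'(\pi)=q^{n/2}|G_n|^{-1}\sum_u\operatorname{tr}\pi(u)$.
Sum $\operatorname{tr}\pi(u)$ over the pairs consisting of a unipotent $u$ and a $k$-dimensional subspace of $\ker(u-1)$.
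For a fixed subspace, $u$ runs over the elements of its stabilizer whose Levi part is $(1,u')$ with $u'$ unipotent.
This gives
$$\frac{q^{n/2+\binom k2}}{|G_n|}\sum_u\binom{\dim\ker(u-1)}{k}_q\operatorname{tr}\pi(u)
=\sum_{\sigma\in\operatorname{Irr}G_k}D(\sigma)D'(\pi/\sigma).$$
For $n>0$ the kernel is nonzero, and $\sum_k(-1)^kq^{\binom k2}\binom jk_q=0$ for $j>0$. Hence
$$\sum_k\sum_{\sigma\in\operatorname{Irr}G_k}(-1)^kD(\sigma)D'(\pi/\sigma)=0\qquad(n>0).$$
These relations determine $D'$ by induction on $n$.
By (\ref{eqn:Orth}) and (\ref{eqn:Degree}) they are solved by
$$D'(\pi_{\mu})=(-1)^n\prod_{\theta}(-1)^{|\mu(\theta)|}D_{\mu(\theta)'}(q_{\theta}).$$
The required scalar is $q^{\binom n2}D'(\pi_{\mu})/D(\pi_{\mu})$,
and $D_{\nu'}/D_{\nu}=q^{\kappa_{\nu}/2}$ by (\ref{eqn:D}).
\end{proof}

\section{The Counting Formula}
\label{sec:Formula}

In this section we prove Theorem \ref{thm:Main}.

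\subsection{A product over $\Theta$}
The indicator function of a scalar $c\in G_n$ is
$$g\mapsto\frac1{|G_n|}\sum_{\pi\in\operatorname{Irr}G_n}\dim\pi\cdot\operatorname{tr}\pi(gc^{-1}).$$
Apply this to each relation (\ref{eqn:Relation}), with a representation $\pi_i$ at the vertex $i$,
and sum over all $a_e$, $b_e$ and $u_{i,j}$.
The product of the traces is linear in each tensor
$\pi_{t(e)}(1+b_ea_e)^{-1}\otimes\pi_{h(e)}(1+a_eb_e)$, also when $e$ is a loop, and in each $\pi_i(u_{i,j})$.
So the sum over each of them may be replaced by the scalar found in Theorem \ref{thm:Edge} or Lemma \ref{lm:Unip}.
In particular the order of the factors is irrelevant.
The remaining traces contribute $\dim\pi_i$ times the central character at $\xi_i^{-1}$.

A tuple $(\pi_i)$ is the same as a map $\vec\mu:\Theta\to\cP^I$ with $\sum_{\theta}d_{\theta}|\vec\mu(\theta)|=\alpha$.
Using $(\dim\pi_i/|G_{\alpha_i}|)^2=q^{-\alpha_i^2}D(\pi_i)^2$ and (\ref{eqn:T}), we get
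$$\frac{|X_{\alpha}(\xi)(\bF_q)|}{|GL_{\alpha}(\bF_q)|}
=(-1)^{\gamma\cdot\alpha}q^{p(\alpha)-1}\sum_{\vec\mu}\prod_{\theta}
T_{\vec\mu(\theta)}(q_{\theta})\,\omega_{\theta}\big(\xi^{|\vec\mu(\theta)|}\big)^{-1}.$$
Hence the left-hand side of (\ref{eqn:Main}) equals
\begin{equation} \label{eqn:Euler}
\prod_{\theta\in\Theta}Z\Big(q^{d_{\theta}};\ \big(\omega_{\theta}(\xi_i)^{-1}y_i^{d_{\theta}}\big)_{i\in I}\Big).
\end{equation}

\subsection{Taking the logarithm}
Put $f_{\alpha}(q)=(-1)^{\gamma\cdot\alpha}\Omega_{\alpha}(q)/[1]^2$.
By (\ref{eqn:Omega}) the logarithm of (\ref{eqn:Euler}) is
$$\sum_{\alpha\neq0}\sum_{n\geq1}\frac{f_{\alpha}(q^n)y^{n\alpha}}{n}
\sum_{\theta:\ d_{\theta}|n}d_{\theta}\,\omega_{\theta}(\xi^{\alpha})^{-n/d_{\theta}}.$$
Composing the members of the orbits $\theta$ with $d_{\theta}|n$ with the norm from $\bF_{q^n}$ to $\bF_{q_{\theta}}$
produces every character of $\bF_{q^n}^{\times}$ exactly once.
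The norm of $c\in\bF_q^{\times}$ is $c^{n/d_{\theta}}$.
So the inner sum is the sum of all characters of $\bF_{q^n}^{\times}$ at $\xi^{-\alpha}$.
It is $q^n-1$ if $\xi^{\alpha}=1$, and zero otherwise.
Therefore (\ref{eqn:Euler}) equals
$$\Exp\Big((q-1)\sum_{\alpha\neq0,\ \xi^{\alpha}=1}f_{\alpha}(q)y^{\alpha}\Big).$$
Since $(q-1)/[1]^2=q/(q-1)$, this proves (\ref{eqn:Main}).

\subsection{Complex parameters} \label{sec:Complex}
Fix $\alpha$ and $\xi\in(\bC^{\times})^I$.
Let $R\subset\bC$ be generated by the $\xi_i^{\pm1}$ and by $(\xi^{\alpha'}-1)^{-1}$
for those $0<\alpha'\leq\alpha$ with $\xi^{\alpha'}\neq1$.
The set of $0<\alpha'\leq\alpha$ with $\xi^{\alpha'}=1$ is unchanged by any homomorphism $R\to\bF_q$.
So (\ref{eqn:Main}) gives the same rational function for the number of points of every reduction of $X_{\alpha}(\xi)$.
By \S\ref{sec:Katz}, this function is the $E$-polynomial of $X_{\alpha}(\xi)$.

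\subsection{Generic parameters}
Let $\xi$ be generic for $\alpha$.
Then only one term on the right-hand side of (\ref{eqn:Main}) contributes to $y^{\alpha}$, and
\begin{equation} \label{eqn:Generic}
(q-1)\frac{|X_{\alpha}(\xi)(\bF_q)|}{|GL_{\alpha}(\bF_q)|}=q^{p(\alpha)}\Omega_{\alpha}(q).
\end{equation}
Suppose a graded subspace of dimension $\alpha'$ is stable under all the maps of a solution.
Restrict (\ref{eqn:Relation}) to it and multiply the determinants over $i$.
Since $\det(1+ab)=\det(1+ba)$, we get $\xi^{\alpha'}=1$.
Hence every solution is absolutely simple and has only scalar automorphisms.
So (\ref{eqn:Generic}) is the number of isomorphism classes.

Over $\bC$ it follows that $X_{\alpha}(\xi)\to M_{\alpha}(\xi)$ is a principal bundle for the connected group
$GL_{\alpha}/\bC^{\times}$, and $E$-polynomials are multiplicative in such bundles.
By \S\ref{sec:Complex} and (\ref{eqn:Generic}), the $E$-polynomial of $M_{\alpha}(\xi)$ is
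$q^{p(\alpha)}\Omega_{\alpha}(q)$. Theorem \ref{thm:Main} is proved.

\begin{proposition} \label{prop:Int}
For every $\alpha\neq0$ there are integers $N_{g,\alpha}$ such that
$$\Omega_{\alpha}(q)=\sum_{0\leq g\leq p(\alpha)}N_{g,\alpha}[1]^{2g}.$$
\end{proposition}

\begin{proof}
The group $\bZ^I/\bZ\alpha$ has cyclic torsion, so it embeds in $\bC^{\times}$.
An embedding gives a generic $\xi$. Hence $q^{p(\alpha)}\Omega_{\alpha}\in\bZ[q]$. Now use (\ref{eqn:Palin}).
\end{proof}

\section{Local Toric Surfaces}
\label{sec:Toric}

\subsection{The Gromov-Witten side}
Let $S$ and $C_1,\dots,C_l$ be as in the Introduction, and let $s_i=C_i^2$.
Let $F=\sum_{g,\,\beta\neq0}GW_{g,\beta}\lambda^{2g-2}Q^{\beta}$ be the Gromov-Witten potential of the total space of $K_S$.
In classes with $K_S\cdot\beta=0$ the invariants are defined by localization, using the torus that preserves the volume form.
The Gopakumar-Vafa invariants are the unique rational numbers such that
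\begin{equation} \label{eqn:GVDef}
F=\sum_{\beta\neq0}\sum_{g\geq0}\sum_{k\geq1}\frac{n_{g,\beta}}{k}\Big(2\sin\frac{k\lambda}2\Big)^{2g-2}Q^{k\beta}.
\end{equation}
Localization reduces $F$ to the integrals (\ref{eqn:Hodge}), and (\ref{eqn:Zhou}) then gives
(\cite{Zho2, LLZ}; see also \cite{LLLZ})
\begin{equation} \label{eqn:Iqbal}
\exp F=\sum_{\mu^1,\dots,\mu^l}\prod_{i\in\bZ/l}\cW_{\mu^i,\mu^{i+1}}\,
q^{s_i\kappa_{\mu^i}/2}\big((-1)^{s_i}Q^{[C_i]}\big)^{|\mu^i|},\qquad q=e^{\sqrt{-1}\lambda}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:GV}}
By adjunction $\gamma_i=s_i+2$.
Each vertex of the cycle lies on two arrows, so the factors $\cW_{\mu^i}$ in (\ref{eqn:Z}) cancel.
Comparing with (\ref{eqn:Iqbal}) we find
$$\exp F=Z(q;y)\big|_{y_i=Q^{[C_i]}}.$$
Each $\beta$ comes from finitely many $\alpha$, and for these
$$\gamma\cdot\alpha=-K_S\cdot\beta,\qquad
p(\alpha)=1+\frac12\Big(\sum_is_i\alpha_i^2+2\sum_i\alpha_i\alpha_{i+1}-\gamma\cdot\alpha\Big)=g_{\beta}.$$
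Note that $(2\sin(k\lambda/2))^2=-[k]^2$.
So (\ref{eqn:Omega}), Proposition \ref{prop:Int} and the uniqueness in (\ref{eqn:GVDef}) give
$$n_{g,\beta}=(-1)^{K_S\cdot\beta+g-1}\sum_{\alpha\mapsto\beta}N_{g,\alpha}.$$
On the other hand, by Theorem \ref{thm:Main},
$$|M_{\beta}(\bF_q)|=\sum_{\alpha\mapsto\beta}q^{g_{\beta}}\Omega_{\alpha}(q)
=\sum_g\sum_{\alpha\mapsto\beta}N_{g,\alpha}\,q^{g_{\beta}-g}(q-1)^{2g}.$$
This proves (\ref{eqn:GVCount}).

In particular $n_{0,\beta}$ is $(-1)^{K_S\cdot\beta-1}$ times the Euler characteristic of $M_{\beta}(\bC)$.
One also recovers the integrality of $n_{g,\beta}$ and its vanishing for $g>g_{\beta}$.

\begin{remark}
A del Pezzo surface of degree $5$, $4$ or $3$ is deformation equivalent to a toric surface with $-K_S$ nef.
The latter is obtained from the toric del Pezzo surface of degree $6$ by blowing up
one, two or three pairwise nonadjacent fixed points.
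If $-K_S\cdot\beta>0$, then $H^0(C,f^*K_S)=0$ for every connected stable map $f:C\to S$ of class $\beta$.
So $GW_{g,\beta}$ is the integral of the Euler class of a vector bundle and is deformation invariant
(cf. \cite{KM}).
Thus (\ref{eqn:GVCount}) gives the invariants of all local del Pezzo surfaces of degree at least $3$.
\end{remark}

\begin{remark}
The nef condition is what makes $\gamma_i\geq0$.
We have no similar model for curves with $s_i<-2$, or for the vertex with three nonempty legs.
We also compute only $E$-polynomials, and not the individual mixed Hodge numbers.
\end{remark}

\section{Leading Terms at $q=\infty$}
\label{sec:Leading}

In this section $\gamma=0$, and we prove Theorem \ref{thm:Roots}.

\subsection{Roots}
Let $\epsilon_i$ be the standard basis of $\bZ^I$,
and let $(\cdot,\cdot)$ be the symmetric bilinear form with $(\alpha,\alpha)=2-2p(\alpha)$.
For a vertex $i$ without loops put $r_i\alpha=\alpha-(\alpha,\epsilon_i)\epsilon_i$.
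The fundamental region consists of the nonzero $\alpha\in\bN^I$ with connected support
and $(\alpha,\epsilon_i)\leq0$ for all $i$.
The roots are, up to sign, the images under products of the $r_i$ of the elements of this region
and of the $\epsilon_i$ for $i$ without loops.
Roots have connected support, and $r_i$ permutes the positive roots other than $\epsilon_i$ \cite{Kac, CB}.
We set $\Omega_{\alpha}=0$ for $\alpha\notin\bN^I$.

\subsection{Invariance under reflections}

\begin{lemma} \label{lm:Reflect}
If $i$ has no loops, then $\Omega_{\epsilon_i}=1$, and $\Omega_{r_i\alpha}=\Omega_{\alpha}$
for all nonzero $\alpha\in\bN^I$ other than $\epsilon_i$.
\end{lemma}

\begin{proof}
Fix the partitions at the vertices other than $i$.
Let $\nu^1,\nu^2,\dots$ be the partitions at the far ends of the arrows meeting $i$, and let $k=\sum_j|\nu^j|$.
The part of $T_{\vec\mu}$ that depends on $\mu=\mu^i$ is $D_{\mu}^2\prod_j\cH_{\mu,\nu^j}$.
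Use the second expression in (\ref{eqn:H}) and expand $\prod_js_{\nu^j}$ in Schur functions.
This writes $\prod_j\cH_{\mu,\nu^j}$ as a linear combination of the $\cH_{\mu,\nu}$ with $|\nu|=k$,
with coefficients independent of $\mu$.
By the first expression in (\ref{eqn:H}) and by (\ref{eqn:Cauchy}),
\begin{align*}
\sum_{\mu}y_i^{|\mu|}D_{\mu}^2\cH_{\mu,\nu}
&=\frac1{D_{\nu}}\sum_{\rho}D_{\nu/\rho}\sum_{\mu}y_i^{|\mu|}D_{\mu}D_{\mu/\rho}\\
&=\Exp\Big(\frac{y_i}{[1]^2}\Big)\cdot\frac1{D_{\nu}}\sum_{\rho,\eta}c^{\nu}_{\rho\eta}D_{\rho}D_{\eta}\,y_i^{|\rho|}.
\end{align*}
The Littlewood-Richardson coefficients $c^{\nu}_{\rho\eta}$ are symmetric in $\rho$ and $\eta$.
So the last sum is a polynomial invariant under $y_i^j\mapsto y_i^{k-j}$,
and this substitution is the action of $r_i$ on exponents.

Hence $Z/\Exp(y_i/[1]^2)$ is supported on the monoid $\bN^I\cap r_i\bN^I$ and is invariant under its automorphism $r_i$.
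The same then holds for $\Log Z-y_i/[1]^2$.
\end{proof}

\subsection{The fundamental region}
We use an inequality of Kac \cite{Kac}.
A degree estimate of the same kind was made for comet-shaped quivers in \cite{HLRV2}.

\begin{lemma} \label{lm:Fund}
If $\alpha$ is in the fundamental region, then $\Omega_{\alpha}=q^{p(\alpha)}+\text{lower terms}$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ has support $I$.
Put $c(\beta)=-(\beta,\beta)/2$.
For $0<\beta<\alpha$ and $x_i=\beta_i/\alpha_i$ one has
$$(\beta,\alpha-\beta)=\sum_i(\alpha,\epsilon_i)\alpha_ix_i(1-x_i)
+\frac12\sum_{i\neq j}(\epsilon_i,\epsilon_j)\alpha_i\alpha_j(x_i-x_j)^2\leq0.$$
As $\Gamma$ is connected, equality forces $\beta$ to be proportional to $\alpha$, and then $(\alpha,\alpha)=0$.
Summing over the parts of a decomposition $\alpha=\beta_1+\dots+\beta_r$ into nonzero elements of $\bN^I$, we get
\begin{equation} \label{eqn:Kac}
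\sum_jc(\beta_j)\leq c(\alpha).
\end{equation}
For $r\geq2$, equality holds if and only if $c(\alpha)=0$ and all $\beta_j$ are proportional to $\alpha$.

Now expand at $q=\infty$.
By (\ref{eqn:D}), $D_{\mu}^2$ has leading term $q^{-\sum_j\mu_j^2}$.
In the second expression in (\ref{eqn:H}) the exponents of the arguments are strictly decreasing,
so the monomial $x^{\nu}$ of $s_{\nu}$ dominates.
Thus $\cH_{\mu,\nu}$ has leading term $q^{\sum_j\mu_j\nu_j}$.
Call $\beta_j=(\mu^i_j)_{i\in I}$ the $j$-th row of $\vec\mu$. Then
\begin{equation} \label{eqn:Lead}
T_{\vec\mu}=q^{\sum_jc(\beta_j)}\big(1+O(q^{-1})\big).
\end{equation}

The coefficient $\Omega_{\alpha}/[1]^2$ of $y^{\alpha}$ in $\Log Z$ is a $\bQ$-linear combination of products
$T_{\vec\mu_1}(q^k)\cdots T_{\vec\mu_m}(q^k)$ with $k\sum_s|\vec\mu_s|=\alpha$.
Take all nonzero rows of all the factors, each $k$ times.
This is a decomposition of $\alpha$, and the degree of the product is the left-hand side of (\ref{eqn:Kac}).
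The trivial decomposition arises only from the term $T_{\vec\mu}$ whose single row is $\alpha$,
and that term has coefficient $1$.
So if $c(\alpha)\neq0$, the leading term of $\Omega_{\alpha}/[1]^2$ is $q^{c(\alpha)}$.

If $c(\alpha)=0$, write $\alpha=n\delta$ with $\delta$ indivisible.
All the products have degree at most $0$.
Those of degree $0$ involve only tuples $\vec\mu$ with rows $\eta_1\delta,\eta_2\delta,\dots$ for a partition $\eta$,
and each such $T_{\vec\mu}$ tends to $1$.
So the value of $\Omega_{\alpha}/[1]^2$ at $q=\infty$ is the coefficient of $t^n$ in
$$\Log\sum_{\eta\in\cP}t^{|\eta|}=t+t^2+t^3+\cdots,$$
which is $1$. In both cases the lemma follows from $p(\alpha)=c(\alpha)+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Roots}}
(a) We use induction on $\sum_i\alpha_i$.
Suppose $(\alpha,\epsilon_i)>0$ for some $i$. Then $i$ has no loops.
If $\alpha=\epsilon_i$, then $\Omega_{\alpha}=1$ and $p(\alpha)=0$.
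Otherwise $\Omega_{\alpha}=\Omega_{r_i\alpha}$, $p(\alpha)=p(r_i\alpha)$,
and $\alpha$ is a positive root if and only if $r_i\alpha$ is one.
Since $r_i\alpha$ is either outside $\bN^I$ or smaller than $\alpha$, the claim follows.

Suppose next that $(\alpha,\epsilon_i)\leq0$ for all $i$.
If the support of $\alpha$ is connected, apply Lemma \ref{lm:Fund}.
If it is not, then $\alpha$ is not a root.
Setting $y_i=0$ outside the support turns $Z$ into a product over the components of the support, so $\Omega_{\alpha}=0$.

(b) Expand the right-hand side of (\ref{eqn:Main}).
By (a) and \S\ref{sec:Complex}, the $E$-polynomial of $X_{\alpha}(\xi)$ is
$$|GL_{\alpha}(\bF_q)|\,q^{p(\alpha)-1}\sum_{(m_{\beta})}\prod_{\beta}
\Big(\sum_{|\eta|=m_{\beta}}\frac1{z_{\eta}}\prod_{j=1}^{l(\eta)}
\frac{\Omega_{\beta}(q^{\eta_j})}{1-q^{-\eta_j}}\Big).$$
Here $\beta$ runs over the positive roots with $\xi^{\beta}=1$,
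the multiplicities satisfy $\sum_{\beta}m_{\beta}\beta=\alpha$,
and $z_{\eta}$ is the order of the centralizer of a permutation of cycle type $\eta$.
Since $\sum_{|\eta|=m}z_{\eta}^{-1}=1$, the bracket has leading term $q^{m_{\beta}p(\beta)}$.
So a decomposition $\alpha=\beta_1+\dots+\beta_r$ contributes a function of degree
$\alpha\cdot\alpha-1+p(\alpha)+\sum_jp(\beta_j)$ with leading coefficient $1$.
These leading terms cannot cancel, and (b) follows from \S\ref{sec:Katz}.

(c) The left-hand sides of (\ref{eqn:Relation}) define a morphism from an open subset of an affine space of dimension
$2\sum_e\alpha_{t(e)}\alpha_{h(e)}$ to the subgroup $\{\prod_i\det g_i=1\}$ of $GL_{\alpha}$.
This subgroup has dimension $\alpha\cdot\alpha-1$, and $X_{\alpha}(\xi)$ is a fiber of the morphism.
So each of its components has dimension at least
$$2\sum_e\alpha_{t(e)}\alpha_{h(e)}-\alpha\cdot\alpha+1=\alpha\cdot\alpha-1+2p(\alpha).$$
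By (b) there is exactly one component of this dimension and none of larger dimension.
For generic $\xi$ no decomposition with $r\geq2$ exists,
and the orbits have dimension $\alpha\cdot\alpha-1$. This gives the last statement.

\section{Examples}
\label{sec:Examples}

Throughout this section $s=[1]^2=(q-1)^2/q$.

\subsection{One arrow}
Take $m=1$, $n=2$ and the trivial representations in Theorem \ref{thm:Edge}.
The number of pairs with $ba\neq-1$ is $q^4-q(q^2-1)$. This agrees with
$$q^2\cH_{(1),(2)}=q^2\big(1+s(1+q)\big)=q^4-q^3+q.$$

\subsection{The dimension vector $(1,\dots,1)$}
We have $D_{(1)}^2=1/s$ and $\cH_{(1),(1)}=1+s$.
Taking the logarithm selects the connected spanning subgraphs $\Gamma'$ of $\Gamma$, so
$$\Omega_{(1,\dots,1)}=\sum_{\Gamma'}s^{b_1(\Gamma')}.$$
This is the case studied in \cite{DMS}.

\subsection{One loop}
Let $\Gamma$ be a single loop and $\gamma=0$. By \cite[I.5, Example 28]{Mac},
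$$Z=\sum_{\mu,\rho}D_{\mu/\rho}^2\,y^{|\mu|}=\Exp\Big(\Big(1+\frac1s\Big)\frac{y}{1-y}\Big),$$
so $\Omega_n=1+s$ for all $n\geq1$.
If $\xi\in\bF_q$ is a primitive $n$-th root of unity, there are therefore $q^2-q+1$ conjugacy classes of pairs of
$n\times n$ matrices such that $1+ab$ is invertible and equal to $\xi(1+ba)$.

\subsection{Local $\bP^2$}
Here $\Gamma$ is a triangle and $\gamma=(3,3,3)$.
From (\ref{eqn:Z}) and (\ref{eqn:Omega}) one finds, up to permutation of the entries,
\begin{align*}
\Omega_{(1,0,0)}&=1, & \Omega_{(2,0,0)}&=1, & \Omega_{(1,1,0)}&=1,\\
\Omega_{(3,0,0)}&=s+2, & \Omega_{(2,1,0)}&=s+3, & \Omega_{(1,1,1)}&=s+3.
\end{align*}
For instance, there are $q(s+2)=q^2+1$ conjugacy classes of triples of unipotent $3\times3$ matrices
whose product is a given primitive cube root of unity.
The variety $M_{(1,1,1)}$ is a surface $AB=\prod_{i=1}^3(c_ix-1)$, $x\neq0$, with distinct nonzero $c_i$.
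It has $(q-1)^2+3q=q(s+3)$ points, as predicted.

Summing over $\alpha$ in degrees $d=1,2,3$ gives
$$|M_1(\bF_q)|=3,\qquad |M_2(\bF_q)|=6,\qquad |M_3(\bF_q)|=27q+10(q-1)^2.$$
By (\ref{eqn:GVCount}) this means
$$n_{0,1}=3,\qquad n_{0,2}=-6,\qquad n_{0,3}=27,\qquad n_{1,3}=-10,$$
which are the known values.

\end{document}
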